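\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\mathrm{e}}
\newcommand{\curl}{\operatorname{curl}}
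\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1}: \emph{#2}.\par\noindent}
\allowdisplaybreaks

\begin{document}

\title{High-contrast random dielectric networks:\\ band gaps and localisation of light}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Anderson localisation for the three-dimensional Maxwell system in a lossless, non-magnetic, two-phase dielectric which is statistically isotropic and has no underlying periodic structure. The medium is the Poisson--Voronoi open-cell foam, made of thin wires with random radii and large constant permittivity. Its spectrum is the whole real line. In a frequency window whose endpoints have arbitrarily large ratio the spectrum is pure point, the eigenfunctions decay exponentially, and wave packets do not spread. The main ingredient is a deterministic estimate, which shows that every uniformly connected, non-degenerate network of such wires has a complete photonic band gap. As a consequence, complete gaps exist in infinite, isotropic, disordered media, and they do not require hyperuniformity.

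\medskip
\noindent{\bf 2020 MSC classes:} primary 35Q61, 82B44; secondary 35B27, 35P05, 47B80, 60D05, 78A48.
\end{abstract}

\tableofcontents

\section{Introduction}

Waves in a disordered medium may be trapped by interference. In the 1980s John \cite{john84} and Anderson \cite{anderson} asked whether this can happen to light in three dimensions. In a lossless non-magnetic dielectric with permittivity $\e(x)\ge1$, the question concerns the spectral type of the Maxwell system
\begin{equation}\label{maxwell}
\e\,\partial_tE=\curl H,\qquad \partial_tH=-\curl E
\end{equation}
with random $\e$. The two usual mechanisms for Schr\"odinger operators are not available here. Long waves scatter weakly, so that low frequency does not help, and a large coefficient does not create a barrier.

One way around this, proposed in \cite{john87}, is to start from a crystal with a spectral gap and to perturb it. Figotin and Klein \cite{FK} proved localisation for random perturbations of a periodic dielectric which is assumed to have a gap. Combes, Hislop and Tip \cite{CHT} studied band edge localisation in the same setting, and Klein and Koines \cite{KK} obtained strong dynamical localisation for general classical waves. Periodic media with gaps were constructed by Figotin and Kuchment \cite{FKu} in two dimensions and by Filonov \cite{filonov} in three, the latter with variable permeability. High-contrast periodic Maxwell systems have also been studied by homogenisation, see, e.g., \cite{BBF,CC,LS}. Recently, localisation was proved for the capacitance operators of scalar high-contrast resonators \cite{ammari}, again with periodic geometry.

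For \emph{amorphous} dielectrics the evidence is numerical and experimental, and it is mixed. Skipetrov and Sokolov \cite{SS} found no localisation among random point scatterers, and attributed this to coupling through longitudinal fields. Yamilov et al.\ \cite{yamilov} found localisation among conducting spheres, but none among dielectric spheres of refractive index up to $10$. The metallic case has since been observed in experiments \cite{goicoechea}. On the other hand, simulations of finite samples show signs of localisation in strongly correlated dielectric networks \cite{haberko} and in dense powders \cite{grynko}. To the best of our knowledge, localisation has not been proved for any statistically isotropic, ergodic, three-dimensional dielectric.

A related question is whether such a medium can have a \emph{complete band gap}, that is, an interval of frequencies free of spectrum. Gaps are seen in finite samples of disordered networks \cite{edagawa,florescu}, but many of them close as the sample grows. In the two-dimensional study \cite{KST} the only survivors were networks derived from stealthy hyperuniform point patterns. Whether isotropic complete gaps exist in infinite volume is posed as an open problem in \cite[Section~14.2]{torquato} and, recently, in \cite{steinegger}.

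Related phenomena appear in the work of Capoferri, Cherdantsev and Vel\v{c}i\'c \cite{CCV} on high-contrast random elliptic systems, and in its scalar predecessor \cite{CCV2}. There, gaps are caused by micro-resonances, with no need for periodicity, and the spectrum is decided cube by cube. A large cube on which the averaged resonant response (Zhikov's matrix) is negative definite supports no quasimodes. Atypical cubes, which almost surely occur somewhere in space, may support them, and so produce spectrum inside the gaps of the typical medium. Such spectrum is a natural candidate for localisation.

In this paper we establish a similar picture for \eqref{maxwell}. Isolated inclusions would interact through the longitudinal fields mentioned above, so we take as resonators the \emph{cycles of a connected network} of thin dielectric wires. We show that typical cubes of such a network support no quasimodes in a wide range of frequencies, and that the spectrum which atypical cubes create in that range is localised. This answers both questions in the affirmative, in dimension three and at sufficiently high contrast.

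\subsection*{Structure of the paper}
\addcontentsline{toc}{subsection}{Structure of the paper}

Section~\ref{s:problem} describes the networks, the random model and the operator, and ends with a list of notation. Section~\ref{s:main} gives an overview of the results and of their scope.

Section~\ref{s:gap} is deterministic and contains the gap estimate.

Section~\ref{s:loc} deals with the Poisson--Voronoi foam. We identify its spectrum in Subsection~\ref{ss:atypical}, estimate finite cubes in Subsections~\ref{ss:typical} and~\ref{ss:msa}, and prove localisation in Subsection~\ref{ss:loc}.

Section~\ref{s:examples} gives examples of networks with complete gaps. Two auxiliary results are proved in Appendix~\ref{s:app}.

\section{Statement of the problem}\label{s:problem}

\subsection{Probabilistic and geometric setting}

We write $B(x,r)$ for an open ball in $\R^3$ and $\square^L_x:=x+(-L/2,L/2)^3$. If $Q=\square_x^L$, then $tQ:=\square_x^{tL}$. Unless otherwise stated, $C$ and $c$ denote positive absolute constants.

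A \emph{network} is a locally finite collection of closed segments in $\R^3$, called \emph{edges}. Their endpoints are the \emph{vertices}, their union is denoted by $\Gamma$, and $|e|$ is the length of the edge $e$. Given $0<\rho<1/2$, every edge carries a radius $r_e\in[\rho,2\rho]$. The dielectric occupies the union of the \emph{wires},
\begin{equation}\label{def D}
D:=\bigcup_e\{x:\dist(x,e)<r_e\}.
\end{equation}

\begin{definition}\label{def regular}
Let $N\ge2$ and $0<\delta\le1/2$. A network is \emph{$(N,\delta)$-regular} on an open set $U\subseteq\R^3$ if the following hold.
\begin{enumerate}[(a)]
\item Edges have length at most $N$, and every unit ball meets at most $N$ edges.
\item Distinct vertices are at distance at least $\delta$, and so are edges without a common endpoint. Distinct edges with a common endpoint form an angle of at least $\delta$.
\item Every point of $U$ is within distance $N$ of a vertex. Any two vertices $v,w$ which are within distance $2N$ of $U$ and satisfy $|v-w|\le4N$ are joined by a path of edges in $B(v,10N)$.
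\end{enumerate}
\end{definition}

\begin{remark}
Conditions (a) and (b) exclude degenerate configurations, and (c) excludes large holes and long detours. None of them imposes order at large scales. In the random model $N$ and $\delta^{-1}$ grow with $U$, so we shall need to track the dependence on both.
\end{remark}

Let $\cP$ be a Poisson process of unit intensity in $\R^3$. Given $\cP$, attach to its three-element subsets $\tau$ independent random variables $r_\tau$, uniformly distributed on $[\rho,2\rho]$, and put
\begin{equation}\label{def etau}
e_\tau:=\{x:\ |x-p|=\dist(x,\cP)\ \text{for all }p\in\tau\}.
\end{equation}
Almost surely no four points of $\cP$ are coplanar, no five are cospherical, and the Voronoi cells form a locally finite face-to-face tessellation by bounded polytopes \cite[Section~10.2]{SW}. Its edges are the non-empty sets $e_\tau$.

\begin{definition}\label{def foam}
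The \emph{Poisson--Voronoi foam} is the network with edges $e_\tau\neq\emptyset$ and radii $r_\tau$.
\end{definition}

The law of the foam is invariant under all isometries of $\R^3$. By the \emph{data in} a set $A$ we mean $\cP\cap A$ together with the radii of its triples. Data in disjoint sets are independent. We take the probability space to be complete, so that projections of Borel sets, such as events of the form ``there is a frequency at which\dots'', are measurable.

\subsection{Our mathematical model}

Given a contrast $\kappa>1$, we put
\begin{equation}\label{parameters}
\e:=1+(\kappa-1)\one_D,\qquad T:=\kappa\rho^2,\qquad \Lambda:=\log(1/\rho).
\end{equation}
Up to constants, $T$ is the capacitance and $\Lambda$ the self-inductance of a wire of unit length. For fields with values in $\mathbb C^3$ we write $\|H\|$ for the $L^2$-norm and $\|E\|_w^2:=\int w|E|^2$. For pairs $u=(E,H)$ we use the energy norms
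\[
\|u\|_U^2:=\int_U\big(\e|E|^2+|H|^2\big),\qquad \|u\|:=\|u\|_{\R^3}.
\]

\begin{definition}\label{def M}
The \emph{Maxwell operator} is the self-adjoint operator
\[
\M(E,H):=(i\e^{-1}\curl H,\,-i\curl E)
\]
in the energy space, with domain $\mathcal D(\M)=\{(E,H):E,H,\curl E,\curl H\in L^2\}$.
\end{definition}

System \eqref{maxwell} reads $i\partial_tu=\M u$. The map $(E,H)\mapsto(E,-H)$ is unitary and anticommutes with $\M$, so it suffices to consider positive frequencies $\omega$. To measure how well an open set $U$ supports quasimodes, we define
\begin{equation}\label{def s}
s(U,\omega):=\inf\big\{\|(\M-\omega)u\|:\ u\in\mathcal D(\M)\text{ has compact support in }U,\ \|u\|=1\big\}.
\end{equation}
This quantity depends only on $\e|_U$, is non-increasing in $U$, and is $1$-Lipschitz in $\omega$.

If $\psi$ is a real Lipschitz function, then $[\M,\psi]u=(i\e^{-1}\nabla\psi\times H,-i\nabla\psi\times E)$. Since $\e\ge1$,
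\begin{equation}\label{commutator}
\|[\M,\psi]u\|\le\big\||\nabla\psi|\,u\big\|.
\end{equation}
Hence compactly supported fields form a core, and $s(\R^3,\omega)=\dist(\omega,\sigma(\M))$.

We call $u\in L^2(U)$ an \emph{$\omega$-solution in $U$} if $\M u=\omega u$ in $U$ in the sense of distributions. Then $(\M-\omega)(\psi u)=[\M,\psi]u$ for $\psi$ with compact support in $U$. Choosing $\psi$ equal to $1$ on $\square_x^L$ and supported in $\square_x^{L+2r}$, with Lipschitz constant arbitrarily close to $1/r$, we obtain
\begin{equation}\label{cutoff}
r\,s(U,\omega)\,\|u\|_{\square_x^L}\le\|u\|_{\square_x^{L+2r}\setminus\square_x^L}\qquad\text{whenever }\square_x^{L+2r}\subseteq U.
\end{equation}

\subsection*{List of notation}
\addcontentsline{toc}{subsection}{List of notation}
\begin{center}
\begin{tabular}{ll}
\hline
\textbf{Symbol}&\textbf{Description}\\ \hline\hline
$A\lesssim B$ & $A\le N^CB$ with an absolute constant $C$\\
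$\Gamma$, $D$ & Union of the edges and union of the wires \eqref{def D}\\
$\e$, $\kappa$, $T$, $\Lambda$ & Permittivity and parameters \eqref{parameters}\\
$J_I$, $H_I$ & Current and magnetic field \eqref{def JI} of a cycle $I$\\
$L_k$, $M_k$, $m_k$, $\nu_k$ & Length scales and exponents \eqref{scales}\\
$\M$, $\sigma(\M)$ & Maxwell operator (Definition~\ref{def M}) and its spectrum\\
$N$, $\delta$ & Regularity parameters, Definition~\ref{def regular}\\
$\Pi$ & Orthogonal projection in $L^2$ onto divergence-free fields\\
$s(U,\omega)$ & Smallest error \eqref{def s} of a quasimode supported in $U$\\
$\W$ & Frequency window \eqref{window}\\ \hline
\end{tabular}
\end{center}

\section{Main results}\label{s:main}

Our \textbf{first main result} is Theorem~\ref{thm gap}. If a network is $(N,\delta)$-regular on $U$ and $T\ge\Lambda$, then $U$ supports no quasimodes at frequencies with $K/\Lambda\le T\omega^2\le1/K$, where $K$ is polynomial in $N$ and logarithmic in $1/\delta$. Hence every network which is regular on $\R^3$ has a complete band gap once its wires are thin enough and $T\ge\Lambda$. The ratio of the edges of the gap tends to infinity as $\rho\to0$.

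\medskip
Our \textbf{second main result}, and the principal one, is Theorem~\ref{thm loc}. The spectrum of the Poisson--Voronoi foam is $\R$ (Proposition~\ref{prop spectrum}). Fix $0<\alpha<1/2$ and let $\Lambda\le T\le\Lambda^{1/\alpha}$. For small $\rho$, the foam exhibits exponential and strong dynamical localisation in the whole window $\Lambda^{\alpha-1}\le T\omega^2\le\Lambda^{-\alpha}$. After a change of the unit of length, the window can be made to contain any prescribed compact interval of positive frequencies.

\medskip
Our \textbf{third main result} is Theorem~\ref{thm isotropic}, which gives a stationary, isotropic, mixing dielectric that has a complete band gap and is not hyperuniform. It rests on Proposition~\ref{prop delone}, by which every Delone set is the vertex set of a regular network.

\medskip
The use of atypical cubes to create spectrum is taken from \cite{CCV,CCV2}. Quasimodes on typical cubes are excluded there by a compactness argument and here by a quantitative estimate, because we work at fixed contrast and without uniform control of the geometry. The role of the logarithmic self-inductance was pointed out for metallic wires in \cite{pendry}, and a circuit model for finite dielectric networks was given in \cite{forestiere}. The induction on scales is a version of the multiscale analysis of \cite{FS,vDK,GK}. The new ingredients are the approximation of an arbitrary field by a cycle (Lemma~\ref{lem approx}) and a Wegner estimate for the foam (Lemma~\ref{lem wegner}), whose disorder is purely geometric.

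The contrast that our proofs require is finite, but far beyond that of optical materials. We make no claim about moderate contrast, or about the independently placed dielectric spheres of \cite{yamilov}.

\section{Regular networks and their spectrum}\label{s:gap}

\begin{theorem}\label{thm gap}
There is an absolute constant $C_0$ with the following property. Let the network be $(N,\delta)$-regular on $U$, let $T\ge\Lambda$, and put $K:=N^{C_0}\log(1/\delta)$. Then, for any choice of the radii $r_e\in[\rho,2\rho]$,
\begin{equation}\label{gap}
s(U,\omega)\ge\frac{\omega}{20}\qquad\text{for all }\omega>0\text{ with }\quad\frac K\Lambda\le T\omega^2\le\frac1K .
\end{equation}
In particular, if $U=\R^3$, these frequencies do not belong to $\sigma(\M)$.
\end{theorem}

\begin{remark}\label{rem gap}
\begin{enumerate}[(i)]
\item There is positive spectrum on both sides of the gap. Indeed, $\sigma(\M)$ is symmetric and unbounded. It also accumulates at $0$, because for divergence-free $H\in H^1$ the pair $(0,H)$ is orthogonal to $\ker\M$ and $\|\M(0,H)\|\le\|\nabla H\|$.
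\item A formal computation, not used below, shows the link with \cite{CCV}. A wire of radius $\rho$ has polarisability $\pi T/(1-\omega^2T\Lambda/2)$ per unit length. The analogue of Zhikov's function is therefore
\[
\beta(\omega^2)\approx\omega^2\Big(1+\frac{cT}{1-\omega^2T\Lambda/2}\Big),
\]
which is negative just above the resonance $T\omega^2=2/\Lambda$. The next resonances are those of the cross-section, at $T\omega^2$ of order one.
\end{enumerate}
\end{remark}

We shall take $C_0\ge5$. If the range in \eqref{gap} is not empty, then $\Lambda\ge K\ge20\log(1/\delta)$. So we assume throughout this section that
\begin{equation}\label{rho small}
\rho\le\delta^{20}.
\end{equation}
Orient the edges arbitrarily. For an edge $e$ from $v$ to $w$, with unit tangent $t_e$, we use the coordinates $x=v+zt_e+y$ with $y\perp t_e$. By Definition~\ref{def regular}(b), if a point $x\in e$ is at distance at least $r$ from both endpoints, $r\le1$, then
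\begin{equation}\label{separation}
\dist(x,e')\ge\delta r/2\qquad\text{for every edge }e'\ne e.
\end{equation}

Fix a radial function $0\le\varphi\in C_0^\infty(B(0,1))$ with integral one. Put $\varphi_\rho:=\rho^{-3}\varphi(\cdot/\rho)$ and $F_\rho:=\varphi_\rho*F$. A \emph{cycle} is a finitely supported family $I=(I_e)$ of complex numbers such that at every vertex the sum over incoming edges equals the sum over outgoing edges. With $\mu_e$ the length measure on $e$, we define
\begin{equation}\label{def JI}
J_I:=\sum_eI_e\,t_e\,\varphi_\rho*\mu_e,\qquad H_I:=\curl(-\Delta)^{-1}J_I.
\end{equation}
The field $J_I$ is smooth, divergence-free and compactly supported in $D$. Hence $H_I\in H^1$ is divergence-free and $\curl H_I=J_I$.

The proof of Theorem~\ref{thm gap} combines two facts. The fields $H_I$ oscillate at frequencies below the gap, and every field with frequency below the top of the gap is close to some $H_I$.

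\begin{lemma}\label{lem inductance}
For every cycle $I$ we have $\displaystyle\|J_I\|_{1/\e}^2\le\frac{CN}{T\Lambda}\|H_I\|^2$.
\end{lemma}

\begin{proof}
Let $S:=\sum_e|I_e|^2|e|$. The function $\varphi_\rho*\mu_e$ is bounded by $C\rho^{-2}$ and has integral $|e|$. At most $N$ of these functions are non-zero at any point. Therefore
\[
\|J_I\|^2_{1/\e}\le CN\kappa^{-1}\rho^{-2}S=CNS/T .
\]
By \eqref{rho small} and \eqref{separation} with $r=\delta/4$, the cylinders $\{|e|/4<z<3|e|/4,\ |y|<\sqrt\rho\}$ are disjoint, and each meets only its own wire. Let $\zeta_e(z)$ be the tent function of height one on $[|e|/4,3|e|/4]$. Define a Lipschitz field $A$ by
\[
A:=\overline{I_e}\,\zeta_e(z)\,\log\frac{\sqrt\rho}{\max(|y|,\rho)}\;t_e
\]
in these cylinders, and by zero elsewhere. The flux of $J_I$ through each cross-section of the cylinder is $I_e$, so $\int J_I\cdot A=\Lambda S/8$. Only derivatives in $y$ contribute to $\curl A$, so $\|\curl A\|^2\le\pi\Lambda S$. Since $\int J_I\cdot A=\int H_I\cdot\curl A$, we get $\|H_I\|^2\ge\Lambda S/(64\pi)$.
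\end{proof}

\begin{lemma}\label{lem approx}
Let $T\ge\Lambda$. If $H\in L^2$ has compact support in $U$ and $\curl H\in L^2$, then there is a cycle $I$ such that
\[
\|\Pi H-H_I\|^2\lesssim T\log(1/\delta)\,\|\curl H\|_{1/\e}^2 .
\]
\end{lemma}

\begin{proof}
Shrinking $U$, we may assume that it is bounded. Put $j:=\curl H$ and $\lambda:=\log(1/\delta)$. The field $\Pi H-H_I$ is divergence-free and its curl is $j-J_I$. By Plancherel's theorem it suffices to find $I$ such that
\begin{equation}\label{dual}
\Big|\int(j-J_I)\cdot F\Big|^2\lesssim T\lambda\,\|j\|^2_{1/\e}\|\nabla F\|^2\qquad\text{for all }F\in C_0^\infty(\R^3;\mathbb C^3).
\end{equation}
We define $I$ by integrating $j$ against Whitney forms \cite{whitney}, built from a partition of unity adapted to the wires. Since $j$ is divergence-free, we are free to subtract gradients from $F$. We choose them so that the remainder is very small in $D$, where the weight $\e$ is large.

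\step{1}{Sleeves and junctions}
Put $h:=20\rho/\delta$, so that $40\rho\le h\le\delta/100$. The \emph{sleeve} of an edge $e$ is
\[
Z_e:=\{h<z<|e|-h,\ |y|<4\rho\}.
\]
The \emph{junction} $Y_v\subset B(v,3h)$ is the open $4\rho$-neighbourhood of the initial pieces, of length $2h$, of the edges at the vertex $v$. The union of the sleeves and the junctions is $\cN:=\{\dist(\cdot,\Gamma)<4\rho\}$. The junctions are disjoint. By \eqref{separation}, points of $Z_e$ are at distance greater than $6\rho$ from all other edges. Hence the sleeves are disjoint, and $Z_e$ meets only the junctions at the endpoints of $e$.

\step{2}{A partition of unity}
For an edge $e$ from $v$ to $w$, let $g_e(z)$ be $0$ for $z\le|e|/3$, $1$ for $z\ge2|e|/3$, and affine in between. We define functions $\phi^{\cN}_v$ on $\cN$ by
\[
\phi_v^{\cN}=1\ \text{ on }Y_v,\qquad \phi_v^{\cN}=1-g_e\ \text{ and }\ \phi_w^{\cN}=g_e\ \text{ on }Z_e,
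\]
all the other functions being zero on these sets. The definitions agree on overlaps.

Let $V$ be the finite set of vertices within distance $2N$ of $U$. For $v\in V$ put
\[
b_v:=(2N-|x-v|)_+,\qquad \phi_v^0:=\frac{b_v}{\max(N,\sum_{w\in V}b_w)},\qquad \phi_v:=\chi\phi_v^{\cN}+(1-\chi)\phi_v^0,
\]
where $\chi:=\min\big(1,(3-\dist(x,\Gamma)/\rho)_+\big)$. Note that $\chi=1$ on $D$. The functions $\phi_v$ are Lipschitz, take values in $[0,1]$ and vanish outside $B(v,2N)$. By Definition~\ref{def regular}(c), $\sum_{v\in V}\phi_v=1$ on $U$. We have $|\cN\cap B(v,2N)|\lesssim\rho^2$, $|\nabla\chi|\le1/\rho$, $|\nabla\phi_v^{\cN}|\le3/\delta$ and $|\nabla\phi_v^0|\lesssim1$. Therefore
\begin{equation}\label{grad phi}
\|\nabla\phi_v\|\lesssim1 .
\end{equation}

\step{3}{The cycle}
In what follows, double sums run over ordered pairs $v,w\in V$ with $|v-w|\le4N$. For other pairs $\phi_v\nabla\phi_w=0$. Choose simple paths $\gamma_{vw}\subset B(v,14N)$ from $v$ to $w$, in such a way that $\gamma_{wv}$ is the reverse of $\gamma_{vw}$, $\gamma_{vv}$ is trivial, and $\gamma_{vw}$ is the edge $[v,w]$ if there is one. Each path has $\lesssim1$ edges. Identifying a path with the unit flow along it, we put
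\[
I:=\sum_{v,w}f_{vw}\gamma_{vw},\qquad f_{vw}:=\int\phi_v\,j\cdot\nabla\phi_w .
\]
We have $\sum_wf_{vw}=0$ and $\sum_vf_{vw}=\int j\cdot\nabla\phi_w=0$. Hence $I$ is a cycle.

\step{4}{Subtracting a gradient at the scale of the edges}
Fix $F$. Let $\bar F_v$ be its mean over $B(v,20N)$, and put $X_v:=\|\nabla F\|_{L^2(B(v,20N))}$ and $X_{vw}:=X_v+X_w$. By Definition~\ref{def regular}(a) and the Poincar\'e inequality,
\begin{equation}\label{poincare}
\sum_{v,w}X_{vw}^2\lesssim\|\nabla F\|^2,\qquad\|F_\rho-\bar F_v\|_{L^2(B(v,2N))}\lesssim X_v,\qquad|\bar F_v-\bar F_w|\lesssim X_{vw}.
\end{equation}
By Lemma~\ref{lem trace}, for every segment $S\subset B(v,15N)$,
\begin{equation}\label{trace}
\int_S|F_\rho-\bar F_v|^2\le C\log\Big(2+\frac{|S|}\rho\Big)X_v^2,\qquad\int_S|\nabla F_\rho|^2\le C\rho^{-2}X_v^2 .
\end{equation}
Put $a_v(x):=\bar F_v\cdot(x-v)$, $c_{vw}:=\int_{\gamma_{vw}}F_\rho\cdot dx$ and
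\begin{equation}\label{def d}
d_{vw}:=a_v-a_w-c_{vw}=(\bar F_v-\bar F_w)\cdot(x-w)-\int_{\gamma_{vw}}(F_\rho-\bar F_v)\cdot dx .
\end{equation}
Then $d_{wv}=-d_{vw}$, and \eqref{poincare}, \eqref{trace} give
\begin{equation}\label{bound d}
|d_{vw}|^2\lesssim\Lambda X_{vw}^2\qquad\text{on }B(v,2N).
\end{equation}
On $U$ we have the identity
\[
G:=F_\rho-\nabla\sum_v\phi_va_v-\sum_{v,w}c_{vw}\phi_v\nabla\phi_w=\sum_v\phi_v(F_\rho-\bar F_v)+\sum_{v,w}d_{vw}\phi_v\nabla\phi_w .
\]
Since $\int J_I\cdot F=\sum_{v,w}f_{vw}c_{vw}$, the first expression for $G$ yields
\begin{equation}\label{identity}
\int(j-J_I)\cdot F=\int j\cdot(F-F_\rho+G).
\end{equation}
The second one, together with \eqref{grad phi}, \eqref{poincare} and \eqref{bound d}, yields
\begin{equation}\label{G air}
\|G\|^2_{L^2(U)}\lesssim\Lambda\|\nabla F\|^2 .
\end{equation}

\step{5}{Estimate in the junctions}
In $U\cap D\cap Y_v$ we have $G=F_\rho-\bar F_v$. The set $Y_v$ is covered by at most $N$ cylinders of radius $4\rho$ and length $3h=60\rho/\delta$. Applying \eqref{trace} on segments parallel to their axes, we obtain
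\begin{equation}\label{junction}
\|F_\rho-\bar F_v\|^2_{L^2(Y_v)}\lesssim\rho^2\lambda X_v^2 .
\end{equation}

\step{6}{Subtracting a gradient in the sleeves}
Let $e$ be an edge from $v$ to $w$ whose sleeve meets $U$. Then $v,w\in V$. In $U\cap D\cap Z_e$ the field $G$ coincides with
\[
G_e:=F_\rho-\bar F_v+g_e(\bar F_v-\bar F_w)+d_{vw}\,g_e'\,t_e=F_\rho-\bar F_v+\nabla(g_ed_{vw}).
\]
Write $f_v(z):=F_\rho(v+zt_e)-\bar F_v$ and $f_w(z):=F_\rho(v+zt_e)-\bar F_w$. On $Z_e$ define
\[
\Phi:=\int_0^zf_v\cdot t_e\,dz'+f_v(z)\cdot y+g_ed_{vw}.
\]
Then $G_e-\nabla\Phi=F_\rho(x)-F_\rho(v+zt_e)-(f_v'(z)\cdot y)\,t_e$. We write the first difference as an integral of $(y\cdot\nabla)F_\rho$ and use the second bound in \eqref{trace} on segments parallel to $e$. This gives
\begin{equation}\label{sleeve1}
\|G_e-\nabla\Phi\|^2_{L^2(Z_e)}\le C\rho^2X_v^2 .
\end{equation}
Since $\gamma_{vw}=e$, formula \eqref{def d} shows that $\Phi$ is small at \emph{both} ends of the sleeve:
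\[
\Phi=\int_0^zf_v\cdot t_e\,dz'+f_v\cdot y\quad(z<2h),\qquad
\Phi=-\int_z^{|e|}f_w\cdot t_e\,dz'+f_w\cdot y\quad(z>|e|-2h).
\]
Let $\theta(z)$ vanish at $h$ and $|e|-h$, equal $1$ on $[2h,|e|-2h]$, and be affine in between. By the Cauchy--Schwarz inequality and \eqref{trace},
\begin{equation}\label{sleeve2}
\|\theta'\Phi\|^2_{L^2(Z_e)}\le C\rho^2\Big(\int_0^{2h}|f_v|^2+\int_{|e|-2h}^{|e|}|f_w|^2\Big)\le C\rho^2\lambda X_{vw}^2 .
\end{equation}
Now $G_e-\nabla(\theta\Phi)=(1-\theta)G_e+\theta(G_e-\nabla\Phi)-\theta'\Phi\,t_e$. The first term is supported in $Y_v\cup Y_w$, where $G_e$ equals $F_\rho-\bar F_v$ or $F_\rho-\bar F_w$ respectively. Hence \eqref{junction}--\eqref{sleeve2} give
\begin{equation}\label{sleeve3}
\|G_e-\nabla(\theta\Phi)\|^2_{L^2(Z_e)}\lesssim\rho^2\lambda X_{vw}^2 .
\end{equation}
Let $\psi_e:=\chi\theta\Phi$ in $Z_e$ and $\psi_e:=0$ elsewhere. This is a Lipschitz function, equal to $\theta\Phi$ in $D\cap Z_e$. By \eqref{poincare}, \eqref{trace} and \eqref{bound d},
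\[
\|\Phi\|^2_{L^2(Z_e)}\lesssim\rho^2\Lambda X_{vw}^2,\qquad\|G_e\|^2_{L^2(Z_e)}\lesssim\rho^2\delta^{-2}\Lambda X_{vw}^2 .
\]
Together with \eqref{rho small}, \eqref{sleeve3} and $|\nabla\chi|\le1/\rho$, this implies
\begin{equation}\label{psi air}
\|\nabla\psi_e\|^2\lesssim\Lambda X_{vw}^2 .
\end{equation}

\step{7}{Conclusion}
In \eqref{identity} we may replace $G$ by $\widetilde G:=G-\sum_e\nabla\psi_e$, where the sum runs over the edges considered in Step~6. We estimate $\widetilde G$ outside $D$ by \eqref{G air} and \eqref{psi air}, in $D\cap Z_e$ by \eqref{sleeve3}, and in the rest of $D$ by \eqref{junction}. We also have $\|F-F_\rho\|\le\rho\|\nabla F\|$. Therefore
\[
\int_U\e\,|F-F_\rho+\widetilde G|^2\lesssim(\Lambda+\kappa\rho^2\lambda)\|\nabla F\|^2\lesssim T\lambda\|\nabla F\|^2 .
\]
The Cauchy--Schwarz inequality now gives \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm gap}]
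Put $\eta:=1/20$. If \eqref{gap} fails, there is a normalised $u=(E,H)\in\mathcal D(\M)$ with compact support in $U$ such that
\[
i\e^{-1}\curl H=\omega(E+f),\qquad-i\curl E=\omega(H+g),\qquad\|(f,g)\|\le\eta .
\]
The first equation gives $\|\curl H\|_{1/\e}\le2\omega$, and the second gives $\|H-\Pi H\|\le\eta$. Let $I$ be the cycle from Lemma~\ref{lem approx}. If $C_0$ is large enough, the two lemmas and the bounds on $T\omega^2$ imply
\[
\|\Pi H-H_I\|\le2\eta,\qquad\|J_I\|_{1/\e}\le\eta\,\omega\|H_I\| .
\]
Thus $\|H-H_I\|\le3\eta$. Testing the second equation with $H_I$, we find
\[
|\langle H+g,H_I\rangle|=\omega^{-1}\Big|\int E\cdot\overline{J_I}\Big|\le\eta\|H_I\| .
\]
Hence $\|H_I\|^2\le5\eta\|H_I\|$, and so $\|H\|\le8\eta$. The two equations also give $\int\e(E+f)\cdot\overline E=\int H\cdot\overline{(H+g)}$, whence $\|E\|_\e^2\le\|H\|^2+\eta$. We arrive at $1=\|u\|^2\le128\eta^2+\eta<1$, a contradiction.
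\end{proof}

\section{Anderson localisation}\label{s:loc}

In this section $\M$ is the Maxwell operator of the Poisson--Voronoi foam.

\subsection{Atypical cubes}\label{ss:atypical}

As in \cite{CCV}, rare regions create spectrum where a typical region has none. For the foam they fill every gap.

\begin{proposition}\label{prop spectrum}
Almost surely $\sigma(\M)=\R$.
\end{proposition}

\begin{proof}
Let $R\in\mathbb N$. With positive probability, $B(x,3R+3)$ contains exactly one point of $\cP$ and this point lies in $B(x,1)$. Then $B(x,R+1)$ lies in the interior of one cell, so $\e=1$ in $B(x,R)$. By independence, almost surely this happens for some $x$, for every $R$. The plane wave $E=(0,\re^{i\omega x_1},0)$, $H=(0,0,\re^{i\omega x_1})$ is an $\omega$-solution in $B(x,R)$. Multiplying it by a cut-off and using \eqref{commutator}, we get $\dist(\omega,\sigma(\M))\le C/R$ for all $\omega\in\R$.
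\end{proof}

\subsection{Typical cubes}\label{ss:typical}

From now on we fix $0<\alpha<1/2$ and assume that $\Lambda\le T\le\Lambda^{1/\alpha}$. We put
\begin{equation}\label{window}
\W:=\{\omega>0:\ \Lambda^{\alpha-1}\le T\omega^2\le\Lambda^{-\alpha}\},\qquad L_0:=\Lambda^3T^{1/2}.
\end{equation}
We take $\rho$ small, depending only on $\alpha$. For $\omega\in\W$ we then have $\kappa^{-1/2}\le(T\Lambda)^{-1/2}\le\omega\le1$.

Let $Q$ be a cube of side $L\ge L_0$. Denote by $\e_Q$ the permittivity obtained by applying \eqref{def etau}, \eqref{def D} and \eqref{parameters} to the data in $5Q$ alone. We call $Q$ \emph{filled} if $\dist(x,\cP)\le L/10$ for all $x\in4Q$. This event is determined by the data in $5Q$, and it fails with probability at most $C\re^{-cL^3}$. If $Q$ is filled, points of $4Q$ have the same nearest points in $\cP$ and in $\cP\cap5Q$, so that $\e=\e_Q$ on $3Q$. Two cubes $Q,Q'$ of the same size are called \emph{separated} if $5Q\cap5Q'=\emptyset$.

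\begin{lemma}\label{lem initial}
Let $Q$ be a cube of side $L_0$. The following holds with probability tending to one as $\rho\to0$, uniformly in $T$. The cube $Q$ is filled and, for every $\omega\in\W$ and every $\omega$-solution $u$ in $3Q$,
\[
s(3Q,\omega)\ge\re^{-\Lambda^2/4},\qquad\|u\|_Q\le\re^{-\Lambda^2}\|u\|_{3Q}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem voronoi}, with probability tending to one $Q$ is filled and $\e$ agrees on $3Q$ with the permittivity of a network which is $(N,\delta)$-regular on $3Q$, where $N=(\log L_0)^{13}$ and $\delta=L_0^{-200}$. Then $K\le(\log L_0)^C\le\Lambda^\alpha$ for small $\rho$. Theorem~\ref{thm gap} gives
\[
s:=s(3Q,\omega)\ge(T\Lambda)^{-1/2}/20\ge\re^{-\Lambda^2/4}\qquad\text{for all }\omega\in\W .
\]
Between $Q$ and $3Q$ we can apply \eqref{cutoff} with $r=3/s$ at least $\lfloor\Lambda^{5/2}/60\rfloor\ge\Lambda^2$ times. Each application gains a factor of $3$.
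\end{proof}

Next we show that two separated cubes are unlikely to support quasimodes of the same frequency. Such estimates are usually obtained by moving all coupling constants along a flow \cite{wegner,klopp}. The foam has no coupling constants, and we use dilations of space instead. These rescale all frequencies and change the law of the data only slightly.

\begin{lemma}\label{lem wegner}
Let $Q,Q'$ be separated cubes of side $L\ge L_0$ and let $0<\eta\le1/2$. Outside an event of probability at most
\[
C\kappa^4L^{12}\sqrt\eta+C\re^{-cL^3},
\]
both cubes are filled and $\max\{s(3Q,\omega),s(3Q',\omega)\}\ge\eta$ for every $\omega\in\W$.
\end{lemma}

\begin{proof}
Let $s_Q(\omega)$ be the quantity $s(3Q,\omega)$ computed with $\e_Q$. Let $\Sigma_Q$ be the part in $[-2,2]$ of the spectrum of the Maxwell operator with permittivity $\e_Q$ on $6Q$, with periodic boundary conditions. The squares of the non-zero points of $\Sigma_Q$ belong to the spectrum of the form $\int\e_Q^{-1}|\curl H|^2\ge\kappa^{-1}\int|\nabla H|^2$ on periodic divergence-free fields. By the min-max principle,
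\begin{equation}\label{count}
\#\Sigma_Q\le C\kappa^{3/2}L^3 .
\end{equation}

Assume that $Q$ is centred at the origin, and let $1\le t\le2$. The permittivity $\e_Q(t\,\cdot)$ is generated by a Poisson process of intensity $t^3$ in $(5/t)Q$, with radii uniform on $[\rho/t,2\rho/t]$. This process can be coupled with $\cP\cap5Q$ so that the two differ with probability at most $C(t-1)L^3$. If they agree and have $n$ points, all the radii can be made to agree except with probability $2(t-1)n^3$. Since $\EE[\#(\cP\cap5Q)^3]\le CL^9$, the laws of $\e_Q$ and $\e_Q(t\,\cdot)$ are at total variation distance at most $C(t-1)L^9$.

Fix $\omega\in\W$ and $0<\eta'\le1$. Suppose that $u$ is supported in $3Q$ and is a quasimode for $\e_Q(t\,\cdot)$, with frequency $\omega$ and relative error less than $\eta'$. Then $u(\cdot/t)$ is supported in $6Q$ and is a quasimode for $\e_Q$, with frequency $\omega/t$ and relative error less than $\eta'/t$. Hence
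\[
\PP\big(s_Q(\omega)<\eta'\big)\le C(t-1)L^9+\PP\big(\dist(\omega/t,\Sigma_Q)<\eta'\big).
\]
For each realisation, the set of $t\in[1,2]$ with $\dist(\omega/t,\Sigma_Q)<\eta'$ has measure at most $8\eta'\,\#\Sigma_Q/\omega\le C\kappa^2L^3\eta'$. Averaging over $t\in[1,1+\sqrt{\eta'}]$, we obtain
\begin{equation}\label{wegner one}
\PP\big(s_Q(\omega)<\eta'\big)\le C\kappa^2L^9\sqrt{\eta'} .
\end{equation}

Now suppose that $s_Q(\omega)<\eta$ and $s_{Q'}(\omega)<\eta$ for some $\omega\in\W$. Then $|\omega-\omega'|<\eta$ for some $\omega'\in\Sigma_{Q'}$. If $\omega''$ is the point of $\W$ closest to $\omega'$, then $s_Q(\omega'')<2\eta$. The set $\Sigma_{Q'}$ is independent of $s_Q$. Conditioning on it and using \eqref{count} and \eqref{wegner one}, we see that this event has probability at most $C\kappa^4L^{12}\sqrt\eta$. It remains to add the probability that one of the cubes is not filled.
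\end{proof}

\subsection{Induction on scales}\label{ss:msa}

For $k\ge0$ put $q_k:=3^{k+6}$ and $n_k:=q_k^2$, and define
\begin{equation}\label{scales}
\begin{gathered}
L_{k+1}:=n_kL_k,\qquad M_k:=L_k/L_0,\qquad\nu_k:=1000\,M_k^{1/2},\\
m_0:=\Lambda^2,\qquad m_{k+1}:=(n_k-55q_k)\,m_k .
\end{gathered}
\end{equation}
Since $\sum_k55/q_k<1/2$ and $M_k^{1/2}\ge3^{6k}$, we have
\begin{equation}\label{scales2}
m_k\ge\tfrac12\Lambda^2M_k,\qquad n_k\le CM_k^{1/2},\qquad\nu_{k+1}=q_k\nu_k,\qquad(3n_k)^6\le\re^{\nu_k/4}.
\end{equation}

\begin{definition}
A cube $Q$ of side $L_k$ is \emph{good at $\omega$} if it is filled, $s(3Q,\omega)\ge\re^{-m_k/4}$, and $\|u\|_Q\le\re^{-m_k}\|u\|_{3Q}$ for every $\omega$-solution $u$ in $3Q$. Otherwise it is \emph{bad at $\omega$}.
\end{definition}

The set of frequencies at which $Q$ is good is determined by the data in $5Q$.

\begin{proposition}\label{prop msa}
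Let $\rho$ be sufficiently small. For every $k\ge0$ and every pair of separated cubes $Q,Q'$ of side $L_k$,
\[
\PP\big(\text{there is }\omega\in\W\text{ at which both }Q\text{ and }Q'\text{ are bad}\big)\le\re^{-\nu_k}.
\]
\end{proposition}

\begin{proof}
The case $k=0$ follows from Lemma~\ref{lem initial}. Assume the claim for $k$, and write $q,n,m$ for $q_k,n_k,m_k$. By \eqref{scales2}, if $\Lambda$ is large then, for all $k$,
\[
m\ge2q,\qquad(3n)^{3/2}\le\re^{m/4}.
\]
Let $Q=\square_x^{L_{k+1}}$. Since $n$ is odd, $3Q$ is tiled by the \emph{small cubes} $Q_z:=\square^{L_k}_{x+L_kz}$, where $z\in\Z^3$ and $|z|_\infty\le i_1:=(3n-1)/2$. Those with $|z|_\infty=i$ form the \emph{$i$-th shell}. The cube $Q$ consists of the shells with $i<i_0:=(n+1)/2$. We call $Q$ \emph{crowded} if, at some $\omega\in\W$, there are $4q$ pairwise separated bad small cubes.

\step{1}{If $Q$ is filled and not crowded, $\omega\in\W$ and $s(3Q,\omega)\ge\re^{-m/4}$, then $Q$ is good at $\omega$}
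A maximal separated family of bad small cubes has at most $4q-1$ members. The index $z$ of any bad small cube is within sup-distance $4$ of the index of a member. Hence the number $J$ of shells containing a bad cube satisfies $J+1\le36q$.

Let $u$ be an $\omega$-solution in $3Q$ and put $b_i:=\max_{|z|_\infty=i}\|u\|_{Q_z}$. By \eqref{cutoff}, for $1\le i\le i_1$ the norm of $u$ on the union of the shells preceding the $i$-th is at most $\re^{m/4}(3n)^{3/2}b_i\le\re^{m/2}b_i$. In particular,
\begin{equation}\label{shell}
\|u\|_Q\le\re^{m/2}b_{i_0},\qquad b_{i-1}\le\re^{m/2}b_i .
\end{equation}
If $i_0\le i<i_1$ and all cubes of the $i$-th shell are good, then
\[
b_i\le6\re^{-m}\max\{b_{i-1},b_i,b_{i+1}\}\le6\re^{-m}\max\{\re^{m/2}b_i,\,b_{i+1}\}.
\]
As $6\re^{-m/2}<1$, this forces $b_i\le\re^{2-m}b_{i+1}$. We use this bound for at least $n-1-J$ of the $n-1$ indices $i_0\le i<i_1$, and \eqref{shell} for the others. We obtain $\|u\|_Q\le\re^{-m'}\|u\|_{3Q}$ with
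\[
m'=(n-1-J)(m-2)-\tfrac12(J+1)m\ge(n-54q)m-2q^2\ge m_{k+1}.
\]
Since also $\re^{-m/4}\ge\re^{-m_{k+1}/4}$, the cube $Q$ is good at $\omega$.

\step{2}{Probability estimates}
Split a family of $4q$ pairwise separated small cubes into $2q$ pairs. The events that the two cubes of a pair are bad at a common frequency are independent. By the induction hypothesis and \eqref{scales2},
\[
\PP(Q\text{ is crowded})\le\big((3n)^6\re^{-\nu_k}\big)^{2q}\le\re^{-3\nu_{k+1}/2}\le\tfrac14\re^{-\nu_{k+1}} .
\]
The same holds for $Q'$. By Lemma~\ref{lem wegner} with $\eta=\re^{-m/4}$ and Step~1, it remains to check that
\[
C\kappa^4L_{k+1}^{12}\re^{-m_k/8}+C\re^{-cL_{k+1}^3}\le\tfrac12\re^{-\nu_{k+1}} .
\]
For small $\rho$ we have $\log\kappa\le3\Lambda$, $\log L_{k+1}\le\Lambda+CM_k$ and $\nu_{k+1}\le CM_k$. Both $m_k$ and $L_{k+1}$ are at least $\Lambda^2M_k/2$. So the inequality holds for all $k$ once $\Lambda$ is large.
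\end{proof}

\subsection{Spectral and dynamical localisation}\label{ss:loc}

We write $\one_x$ for the operator of multiplication by the characteristic function of $\square_x^1$.

\begin{theorem}\label{thm loc}
For every $0<\alpha<1/2$ there is $\rho_0>0$ with the following property. Let $\rho<\rho_0$ and $\Lambda\le\kappa\rho^2\le\Lambda^{1/\alpha}$. Let $\M$ be the Maxwell operator of the Poisson--Voronoi foam, and let $\W$ and $L_0$ be given by \eqref{window}.
\begin{enumerate}[(a)]
\item For all $x,y\in\R^3$,
\[
\EE\Big[\sup_f\|\one_xf(\M)\one_y\|\Big]\le C\exp\big(-c\,(|x-y|/L_0)^{1/3}\big),
\]
where the supremum is over Borel functions with $|f|\le\one_\W$. In particular, almost surely, for all such $f$, all $r\ge0$ and all compactly supported $u_0$ of finite energy,
\begin{equation}\label{moments}
\sup_{t\in\R}\big\||x|^r\re^{-it\M}f(\M)u_0\big\|<\infty .
\end{equation}
\item Almost surely, $\M$ has pure point spectrum in $\W$, and its eigenvalues are dense in $\W$.
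\item Almost surely, every eigenfunction $(E,H)$ with eigenvalue in $\W$ satisfies
\[
\int_{\R^3}\re^{|x|/\xi}\big(\e|E|^2+|H|^2\big)\,dx<\infty,\qquad\xi:=12\Lambda\sqrt T .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The proof is divided into four steps.

\step{1}{Good cubes and spectral projections}
Let $Q$ be a cube of side $L_k$ which is good at $\omega$, and put $\gamma:=\re^{-m_k}$. Let $u\in\mathcal D(\M)$, and let $u'$ be its orthogonal projection onto the closure of
\[
\{(\M-\omega)v:\ v\in\mathcal D(\M)\text{ has compact support in }3Q\}.
\]
For such $v$ we have $|\langle u,(\M-\omega)v\rangle|\le\gamma^{-1/4}\|(\M-\omega)u\|\,\|(\M-\omega)v\|$. Hence $\|u'\|\le\gamma^{-1/4}\|(\M-\omega)u\|$. The difference $u-u'$ is an $\omega$-solution in $3Q$, of norm at most $\|u\|$. Therefore
\[
\|u\|_Q\le\gamma\|u\|+\gamma^{-1/4}\|(\M-\omega)u\| .
\]
It follows that for every interval $\Delta\ni\omega$ of length at most $\gamma$,
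\begin{equation}\label{projection}
\|\one_Q\one_\Delta(\M)\|\le2\gamma^{3/4}.
\end{equation}

\step{2}{Proof of (a)}
We may assume that $5L_k\le|x-y|_\infty<5L_{k+1}$ for some $k\ge0$. The cubes $Q:=\square_x^{L_k}$ and $Q':=\square_y^{L_k}$ are separated. Suppose that at every $\omega\in\W$ one of them is good. Partition $\W$ into at most $2/\gamma$ intervals of length at most $\gamma$. Let $A$ be the union of those which contain a frequency at which $Q$ is good. By \eqref{projection},
\[
\|\one_Q\one_A(\M)\|^2\le\sum_{\Delta\subseteq A}\|\one_Q\one_\Delta(\M)\one_Q\|\le8\gamma^{1/2}.
\]
The same bound holds for $Q'$ and $\W\setminus A$. Splitting $f=f\one_A+f\one_{\W\setminus A}$, we get $\|\one_xf(\M)\one_y\|\le6\gamma^{1/4}$. By Proposition~\ref{prop msa}, the expectation in (a) is at most $6\re^{-m_k/4}+\re^{-\nu_k}$. This gives the claimed bound, because $|x-y|/L_0\le CM_{k+1}\le CM_k^{3/2}$. Summing over $x\in\Z^3$ with polynomial weights, we obtain \eqref{moments}.

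\step{3}{Proof of (b)}
Let $f$ be the characteristic function of $\W$ with the eigenvalues of $\M$ removed. For compactly supported $u_0$ put $u(t)=(E(t),H(t)):=\re^{-it\M}f(\M)u_0$. The fields $u(t)$ lie in the range of $\M$ and $\|\M u(t)\|\le\|u_0\|$. Thus $H(t)$ is divergence-free with bounded curl, and hence bounded in $H^1$. By \eqref{moments} and Rellich's theorem, the family $H(t)$ is precompact in $L^2$.

The spectral measure of $u(0)$ has no atoms. By Wiener's theorem, $u(t_n)\rightharpoonup0$ along some sequence, and so $\|H(t_n)\|\to0$. On the other hand, $(E(t),-H(t))$ lies in the spectral subspace of $-\W$, so it is orthogonal to $u(t)$. This means that $2\|H(t)\|^2=\|u(t)\|^2=\|u(0)\|^2$. We conclude that $u(0)=0$, and therefore $f(\M)=0$. The eigenvalues are dense in $\W$ by Proposition~\ref{prop spectrum}.

\step{4}{Proof of (c)}
Put $Q_{k,z}:=\square_{L_kz}^{L_k}$ for $z\in\Z^3$. Since $\sum_kn_k^3\re^{-\nu_k}<\infty$, the Borel--Cantelli lemma shows that almost surely the following holds for all large $k$. If $\omega\in\W$ and $5\le|z|_\infty\le30n_k$, then $Q_{k,0}$ or $Q_{k,z}$ is good at $\omega$.

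Let $u$ be a normalised eigenfunction with eigenvalue $\omega\in\W$. Since $\|u\|_{Q_{k,0}}\to1$, the cube $Q_{k,0}$ is bad at $\omega$ for large $k$. So all the above cubes $Q_{k,z}$ are good, and they satisfy
\[
\|u\|_{Q_{k,z}}\le6\re^{-m_k}\max_{|z'-z|_\infty\le1}\|u\|_{Q_{k,z'}} .
\]
For $10\le|z|_\infty\le20n_k$ we can iterate this inequality $\lfloor|z|_\infty/2\rfloor$ times. We get
\[
\|u\|_{Q_{k,z}}^2\le\re^{-2m_k|z|_\infty/3}\le\re^{-\Lambda^2M_k|z|_\infty/3}.
\]
On the same cube $|x|/\xi\le2L_k|z|_\infty/\xi=\Lambda^2M_k|z|_\infty/6$. Up to a null set, these cubes cover the complement of a bounded set. Summing over $z$ and $k$ gives (c).
\end{proof}

\section{Examples}\label{s:examples}

The foam has no gap because it has arbitrarily large holes. In the following examples the network is regular on all of $\R^3$, so that Theorem~\ref{thm gap} gives a complete gap. We shall use a simple criterion for Definition~\ref{def regular}(c). Suppose that every point is within distance $R$ of a vertex, and that vertices at distance at most $3R$ are joined by paths of uniformly bounded length. Then any two vertices are joined by a path which stays within a bounded distance of the segment between them. Hence (c) holds for all large $N$.

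\subsection{Example 1: crystals}

Consider a connected network which is periodic with respect to a lattice of rank three, and whose edges meet only at common endpoints. The cubic and diamond networks are of this type. Up to translation there are finitely many edges, and finitely many pairs of edges or vertices within any given distance. Hence the network is regular on $\R^3$. For $T\ge\Lambda$ and small $\rho$ it has a complete gap $(\omega_-,\omega_+)$ with $\omega_+/\omega_-\ge\sqrt\Lambda/K$, and the radii need not be periodic.

\subsection{Example 2: Delone sets}

A set $\cX\subset\R^3$ is a \emph{Delone set} if, for some $r,R>0$, its points are at mutual distance at least $r$ and every point of $\R^3$ is within distance $R$ of $\cX$. We use a variant of the Gabriel graph. Join distinct points $v,w\in\cX$ by an edge if
\begin{equation}\label{gabriel}
(p-v)\cdot(p-w)\ge r^2/4\qquad\text{for all }p\in\cX\setminus\{v,w\}.
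\end{equation}
This rule commutes with isometries.

\begin{proposition}\label{prop delone}
The network \eqref{gabriel} has vertex set $\cX$ and is $(N,\delta)$-regular on $\R^3$, with $N$ and $\delta$ depending only on $r$ and $R$.
\end{proposition}

\begin{proof}
The open ball having an edge as its diameter contains no point of $\cX$. So edges have length at most $2R$, and condition (a) follows.

For distinct edges $[v,w]$ and $[v',w']$ consider the affine function
\[
A(x):=(x-v)\cdot(x-w)-(x-v')\cdot(x-w').
\]
If the edges are within distance $R$, then $|\nabla A|=|v'+w'-v-w|\le6R$. If they have no common endpoint, then $A\le-r^2/4$ on the first and $A\ge r^2/4$ on the second. Their distance is therefore at least $\min\{R,r^2/(12R)\}$. If $v=v'$, then $A(v)=0$, $A(w)\le-r^2/4$ and $A(w')\ge r^2/4$. The unit directions $t,t'$ of the two edges then satisfy $\nabla A\cdot(t'-t)\ge r^2/(4R)$, so their angle is at least $r^2/(24R^2)$. This proves (b).

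If $v\ne w$ are not joined by an edge, some other point $p\in\cX$ satisfies
\[
|p-v|^2+|p-w|^2=|v-w|^2+2(p-v)\cdot(p-w)<|v-w|^2+r^2/2 .
\]
Both terms on the left are at least $r^2$, so both are smaller than $|v-w|^2-r^2/2$. By induction on $n$, points with $|v-w|^2\le nr^2/2$ are joined by a path with at most $2^n$ edges. Thus every point of $\cX$ is a vertex, and (c) follows from the criterion above.
\end{proof}

\subsection{Example 3: random parking}

Let points arrive according to a Poisson process of unit intensity in space-time $\R^3\times(0,\infty)$. Accept a point if no previously accepted point lies at distance less than $1$. This is the random parking process \cite{penrose}. It is well defined, because the expected number of chains of $n$ steps which start at $(x,t)$, go backwards in time and have spatial steps shorter than $1$ is $(4\pi t/3)^n/n!$. Every unit ball receives an arrival, so the accepted points form a Delone set with $r=1$ and $R=2$. Join them by the rule \eqref{gabriel}, and give the edges independent radii, uniform on $[\rho,2\rho]$.

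Recall that a stationary random set $D\subset\R^3$ is \emph{hyperuniform} if $\Var|D\cap B(0,L)|=o(L^3)$ as $L\to\infty$.

\begin{theorem}\label{thm isotropic}
There is an absolute constant $K$ such that the following holds whenever $T\ge\Lambda>K^2$. The law of the above medium is invariant under all isometries and mixing under translations, and the medium is not hyperuniform. Almost surely,
\[
\sigma(\M)\cap\Big[\sqrt{K/(T\Lambda)},\ 1/\sqrt{KT}\Big]=\emptyset .
\]
\end{theorem}

\begin{proof}
The gap follows from Proposition~\ref{prop delone} and Theorem~\ref{thm gap}. To generate the radii, mark each arrival with an independent sequence of uniform variables. Assign each edge to its older endpoint, and give the edges assigned to a vertex the terms of its sequence, in order of length. The medium is then an isometry-equivariant measurable function of a marked Poisson process. This implies invariance and mixing.

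Condition on the edges, and put $V_L:=|D\cap B(0,L)|$. By \eqref{separation}, the middle half of a wire meets no other wire. So, if $e\subset B(0,L-1)$, then $V_L$ increases with $r_e$ at a rate of at least $c\rho$, whatever the other radii. Hence $\EE[V_L\,|\,r_e]$ has variance at least $c\rho^4$. After centring, these variables are the projections of $V_L$ onto mutually orthogonal subspaces. For large $L$ there are at least $cL^3$ of them, and Bessel's inequality bounds the conditional variance of $V_L$ from below by $c\rho^4L^3$. The same bound follows for $\Var V_L$.
\end{proof}

\appendix
\section{Auxiliary materials}\label{s:app}

\subsection{A logarithmic trace inequality}

\begin{lemma}\label{lem trace}
Let $B\subset\R^3$ be a ball, let $F\in H^1(B)$ have mean $\bar F$, and let $S$ be a segment whose $\rho$-neighbourhood lies in $B$. Then
\[
\int_S|F_\rho-\bar F|^2\le C\log\Big(2+\frac{|S|}\rho\Big)\|\nabla F\|^2_{L^2(B)},\qquad\int_S|\nabla F_\rho|^2\le C\rho^{-2}\|\nabla F\|^2_{L^2(B)} .
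\]
\end{lemma}

\begin{proof}
We may assume that $F$ is scalar. The function $F-\bar F$ has an extension $\widetilde F\in H^1(\R^3)$ with $\|\nabla\widetilde F\|\le C\|\nabla F\|_{L^2(B)}$, where by scaling $C$ does not depend on $B$. For $f\in L^2(S)$, the Cauchy--Schwarz inequality in Fourier space gives
\[
\Big|\int_Sf\,\widetilde F_\rho\Big|^2\le\|\nabla\widetilde F\|^2\int_S\int_Sk(x-x')f(x)\overline{f(x')},\qquad k:=\varphi_\rho*\varphi_\rho*\frac1{4\pi|x|}.
\]
Since $0\le k(x)\le C/(\rho+|x|)$, Schur's test bounds the double integral by $C\log(2+|S|/\rho)\|f\|^2_{L^2(S)}$. This proves the first inequality. The second follows from $|\nabla F_\rho|^2\le\varphi_\rho*|\nabla F|^2$ and $\int_S\varphi_\rho(\cdot-x')\le C\rho^{-2}$.
\end{proof}

\subsection{Regularity of the Poisson--Voronoi foam in a cube}

\begin{lemma}\label{lem voronoi}
Let $Q$ be a cube of side $L$. The following holds with probability tending to one as $L\to\infty$. The cube $Q$ is filled, and the edges of the Voronoi cells which meet $4Q$ form a network which is $(N,\delta)$-regular on $3Q$, with $N=(\log L)^{13}$ and $\delta=L^{-200}$.
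\end{lemma}

\begin{proof}
Assume that $Q$ is centred at the origin, and put $R:=\log L$. For points $p_i\in\R^3$, let $\Delta_4$ be the $4\times4$ determinant with rows $(1,p_i)$, and let $\Delta_5$ be the $5\times5$ determinant with rows $(1,p_i,|p_i|^2)$. Consider the following events.
\begin{enumerate}[(i)]
\item $\dist(x,\cP)\le R$ for all $x\in5Q$.
\item Every unit ball contains at most $R$ points of $\cP\cap6Q$.
\item $|\Delta_4|\ge L^{-80}$ and $|\Delta_5|\ge L^{-80}$ for all choices of distinct points of $\cP\cap6Q$.
\end{enumerate}
The first two fail with probabilities at most $CL^3\re^{-cR^3}$ and $CL^3C^R/\lfloor R\rfloor!$, which tend to zero. For the third we use the Remez-type inequality of \cite{BG}: if $F$ is a non-zero real polynomial of degree at most $5$, the subset of a fixed cube where $|F|\le t$ has measure at most $C_Ft^{1/5}$. Both determinants are homogeneous, of degrees $3$ and $5$. Rescaling by $L$, we see that the expected number of tuples violating (iii) is at most $CL^{15}L^{-16}$.

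From now on we assume (i)--(iii) and that $L$ is large. Then $Q$ is filled. By (i) and convexity, if the cell of $p$ meets $4Q$, then it lies in $\overline{B(p,R)}$, and so within distance $2R$ of $4Q$.

\medskip\noindent\emph{Condition (a).}
Edges have length at most $2R$. An edge which meets a unit ball is determined by three points of $\cP\cap6Q$ within distance $R+1$ of its centre. By (ii) there are at most $CR^{12}\le N$ such edges.

\medskip\noindent\emph{Condition (b).}
Let $x$ be a point of the network and $|x'-x|\le1$. If $p$ is a nearest point of $\cP$ to $x'$, then $|x-p|\le\dist(x,\cP)+2|x-x'|$, and hence
\begin{equation}\label{nearly nearest}
0\le|x-p|^2-\dist(x,\cP)^2\le L|x-x'| .
\end{equation}
We claim that the points of $B(x,L^{-86})$ have, altogether, at most four nearest points in $\cP$. Indeed, $\Delta_5$ does not change if each $|p_i|^2$ is replaced by $|x-p_i|^2-\dist(x,\cP)^2$. For five such points \eqref{nearly nearest} would give $|\Delta_5|\le CL^3L^{-85}$, contradicting (iii). Distinct vertices have distinct quadruples of nearest points, so they are at distance at least $L^{-86}$.

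Next let $x\in e_\tau$ and $x'\in e_{\tau'}$, with $\tau\ne\tau'$ and $|x-x'|<\delta$. By the claim, $\tau\cup\tau'$ consists of exactly four points $p_0,\dots,p_3$. Their circumcentre $o$ satisfies
\[
2(p_i-p_0)\cdot(o-x)=|x-p_i|^2-|x-p_0|^2,\qquad i=1,2,3.
\]
By Cramer's rule, (iii) and \eqref{nearly nearest}, we have $|o-x|\le CL^{83}\delta<L^{-86}$. By the claim again, the nearest points of $o$ are among the $p_i$. These are equidistant from $o$, so $o$ is a common endpoint of the two edges.

Finally, two edges with a common endpoint correspond to triples $\{p_0,p_1,p_2\}$ and $\{p_0,p_1,p_3\}$. They are parallel to the vectors $a_i:=(p_1-p_0)\times(p_i-p_0)$, $i=2,3$. We have $|a_i|\le CL^2$ and $|a_2\times a_3|=|p_1-p_0|\,|\Delta_4|$. Moreover, (iii) implies $|p_1-p_0|\ge cL^{-82}$. The sine of the angle between the edges is therefore at least $cL^{-166}\ge\delta$.

\medskip\noindent\emph{Condition (c).}
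Every point of $3Q$ is within distance $2R$ of a vertex of its cell. Let $v,w$ be vertices as in (c), so that $[v,w]\subset4Q$. The edges of each cell form a connected graph, and two cells which intersect share a vertex. Hence $v$ and $w$ are joined by edges of the cells which meet $[v,w]$. These cells lie in $B(v,10N)$.
\end{proof}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{ammari} H.~Ammari, X.~Fu, W.~Jing, J.~Qiu and A.~Uhlmann, Anderson localisation in infinite and finite resonator crystals with long-range interactions. Preprint arXiv:2611.03286 (2026).

\bibitem{anderson} P.~W.~Anderson, The question of classical localization. A theory of white paint?, {\it Phil. Mag. B} {\bf 52} (1985) 505--509.

\bibitem{BBF} G.~Bouchitt\'e, C.~Bourel and D.~Felbacq, Homogenization near resonances and artificial magnetism in three dimensional dielectric metamaterials, {\it Arch. Ration. Mech. Anal.} {\bf 225} (2017) 1233--1277.

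\bibitem{BG} Yu.~A.~Brudnyi and M.~I.~Ganzburg, On an extremal problem for polynomials in $n$ variables, {\it Math. USSR Izv.} {\bf 7} (1973) 345--356.

\bibitem{CCV} M.~Capoferri, M.~Cherdantsev and I.~Vel\v{c}i\'c, High-contrast random systems of PDEs: homogenisation and spectral theory. Preprint, arXiv (December 2023).

\bibitem{CCV2} M.~Cherdantsev, K.~Cherednichenko and I.~Vel\v{c}i\'c, High-contrast random composites: homogenisation framework and new spectral phenomena. Preprint arXiv:2110.00395 (2021).

\bibitem{CC} K.~Cherednichenko and S.~Cooper, Asymptotic behaviour of the spectra of systems of Maxwell equations in periodic composite media with high contrast, {\it Mathematika} {\bf 64} (2018) 583--605.

\bibitem{CHT} J.-M.~Combes, P.~D.~Hislop and A.~Tip, Band edge localization and the density of states for acoustic and electromagnetic waves in random media, {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.} {\bf 70} (1999) 381--428.

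\bibitem{vDK} H.~von Dreifus and A.~Klein, A new proof of localization in the Anderson tight binding model, {\it Comm. Math. Phys.} {\bf 124} (1989) 285--299.

\bibitem{edagawa} K.~Edagawa, S.~Kanoko and M.~Notomi, Photonic amorphous diamond structure with a 3D photonic band gap, {\it Phys. Rev. Lett.} {\bf 100} (2008) 013901.

\bibitem{FK} A.~Figotin and A.~Klein, Localization of classical waves II: electromagnetic waves, {\it Comm. Math. Phys.} {\bf 184} (1997) 411--441.

\bibitem{FKu} A.~Figotin and P.~Kuchment, Band-gap structure of spectra of periodic dielectric and acoustic media. II. Two-dimensional photonic crystals, {\it SIAM J. Appl. Math.} {\bf 56} (1996) 1561--1620.

\bibitem{filonov} N.~Filonov, Gaps in the spectrum of the Maxwell operator with periodic coefficients, {\it Comm. Math. Phys.} {\bf 240} (2003) 161--170.

\bibitem{florescu} M.~Florescu, S.~Torquato and P.~J.~Steinhardt, Designer disordered materials with large, complete photonic band gaps, {\it Proc. Natl. Acad. Sci. USA} {\bf 106} (2009) 20658--20663.

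\bibitem{forestiere} C.~Forestiere, G.~Miano and B.~Miranda, Electromagnetic scattering by networks of high-permittivity thin wires. Preprint arXiv:2102.08830 (2021).

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, {\it Comm. Math. Phys.} {\bf 88} (1983) 151--184.

\bibitem{GK} F.~Germinet and A.~Klein, Bootstrap multiscale analysis and localization in random media, {\it Comm. Math. Phys.} {\bf 222} (2001) 415--448.

\bibitem{goicoechea} A.~Go\"icoechea, A.~Yamilov, C.~Ferise, S.~E.~Skipetrov, H.~Cao and M.~Davy, Experimental observation of three-dimensional Anderson localization of electromagnetic waves. Preprint arXiv:2606.04897 (2026).

\bibitem{grynko} Y.~Grynko and J.~F\"orstner, Resolved Anderson localization of light in dense three-dimensional dielectric disorder. Preprint arXiv:2605.25098 (2026).

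\bibitem{haberko} J.~Haberko, L.~S.~Froufe-P\'erez and F.~Scheffold, Transition from light diffusion to localization in three-dimensional amorphous dielectric networks near the band edge, {\it Nat. Commun.} {\bf 11} (2020) 4867.

\bibitem{john84} S.~John, Electromagnetic absorption in a disordered medium near a photon mobility edge, {\it Phys. Rev. Lett.} {\bf 53} (1984) 2169--2172.

\bibitem{john87} S.~John, Strong localization of photons in certain disordered dielectric superlattices, {\it Phys. Rev. Lett.} {\bf 58} (1987) 2486--2489.

\bibitem{KST} M.~A.~Klatt, P.~J.~Steinhardt and S.~Torquato, Wave propagation and band tails of two-dimensional disordered systems in the thermodynamic limit, {\it Proc. Natl. Acad. Sci. USA} {\bf 119} (2022) e2213633119.

\bibitem{KK} A.~Klein and A.~Koines, A general framework for localization of classical waves: II. Random media, {\it Math. Phys. Anal. Geom.} {\bf 7} (2004) 151--185.

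\bibitem{klopp} F.~Klopp, Localization for some continuous random Schr\"odinger operators, {\it Comm. Math. Phys.} {\bf 167} (1995) 553--569.

\bibitem{LS} A.~Lamacz and B.~Schweizer, A negative index meta-material for Maxwell's equations, {\it SIAM J. Math. Anal.} {\bf 48} (2016) 4155--4174.

\bibitem{pendry} J.~B.~Pendry, A.~J.~Holden, W.~J.~Stewart and I.~Youngs, Extremely low frequency plasmons in metallic mesostructures, {\it Phys. Rev. Lett.} {\bf 76} (1996) 4773--4776.

\bibitem{penrose} M.~D.~Penrose, Random parking, sequential adsorption, and the jamming limit, {\it Comm. Math. Phys.} {\bf 218} (2001) 153--176.

\bibitem{SW} R.~Schneider and W.~Weil, {\it Stochastic and Integral Geometry}, Springer, Berlin (2008).

\bibitem{SS} S.~E.~Skipetrov and I.~M.~Sokolov, Absence of Anderson localization of light in a random ensemble of point scatterers, {\it Phys. Rev. Lett.} {\bf 112} (2014) 023905.

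\bibitem{steinegger} J.~Steinegger, P.~J.~Steinhardt, C.~R\"ath, S.~Torquato and M.~A.~Klatt, Towards stealthy hyperuniform networks with optimal isotropic complete photonic band gaps using a novel inverse design procedure. Preprint arXiv:2607.13199 (2026).

\bibitem{torquato} S.~Torquato, Hyperuniform states of matter, {\it Phys. Rep.} {\bf 745} (2018) 1--95.

\bibitem{wegner} F.~Wegner, Bounds on the density of states in disordered systems, {\it Z. Phys. B} {\bf 44} (1981) 9--15.

\bibitem{whitney} H.~Whitney, {\it Geometric Integration Theory}, Princeton University Press (1957).

\bibitem{yamilov} A.~Yamilov, S.~E.~Skipetrov, T.~W.~Hughes, M.~Minkov, Z.~Yu and H.~Cao, Anderson localization of electromagnetic waves in three dimensions, {\it Nat. Phys.} {\bf 19} (2023) 1308--1313.

\end{thebibliography}
\end{document}
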